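\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main-result}{Theorem~\ref{Thm:Main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\La}{\mathcal L}
\newcommand{\Z}{\mathbb Z}

\title{Embeddings of aperiodic subshifts over arbitrary countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Krieger's embedding theorem for aperiodic subshifts to every countably infinite group $G$, amenable or not. If an aperiodic $G$-subshift $X$ has fewer than $k^{|F|}$ patterns on some finite set $F$, then $X$ embeds into the full shift on $k$ symbols. Up to conjugacy of $X$, this condition is also necessary. The result is a case of an embedding theorem whose targets are strongly irreducible shifts of finite type, and which reduces to Bland's theorem when $G$ is amenable. The proof uses arithmetic coding in place of F{\o}lner tilings and dynamical comparison. We also show that over a free group of finite rank, every aperiodic subshift admits a homomorphism into every nonempty subshift with the finite extension property.
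\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countably infinite group, and let $X$ and $Y$ be subshifts over $G$. A basic problem of symbolic dynamics is to decide whether there is an embedding $X\to Y$, that is, an injective, continuous, shift-commuting map. For $G=\Z$, Krieger's Embedding Theorem \cite{krieger} solves the problem when $Y$ is a mixing shift of finite type (SFT). In particular, an aperiodic $\Z$-subshift embeds into the full shift on $k$ symbols exactly when its topological entropy is less than $\log k$.

Krieger's theorem has been carried to successively larger classes of groups. Lightwood \cite{lightwood_1,lightwood_2} treated aperiodic subshifts over $\Z^d$, and Meyerovitch \cite{meyerovitch} treated arbitrary subshifts over abelian groups. Bland \cite{bland} proved the next theorem for amenable groups with the comparison property, which Glasner and Liu \cite{glasner_liu} have since established for all amenable groups.

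\begin{theorem}[Bland \cite{bland}, Glasner--Liu \cite{glasner_liu}]\label{Thm:Bland}
Suppose $G$ is amenable, $X$ is nonempty and aperiodic, and $Y$ is a strongly irreducible SFT with no global period. If $X$ has smaller topological entropy than $Y$ and admits a homomorphism into $Y$, then $X$ embeds into $Y$.
\end{theorem}

A homomorphism into a full shift always exists. For other targets, Bland and McGoff gave the following sufficient condition in terms of the finite extension property (FEP).

\begin{theorem}[Bland--McGoff \cite{bland_mcgoff}]\label{Thm:BM}
If all finitely generated subgroups of $G$ have polynomial growth, then every aperiodic subshift admits a homomorphism into every nonempty subshift with the FEP.
\end{theorem}

These embedding theorems all code one tile at a time, using tiles whose boundaries are negligible. Non-amenable groups have no such tiles, and dynamical comparison can fail for them \cite{boldrini_prasad}. We know of no embedding theorem of Krieger's type for these groups. In ergodic theory, on the other hand, Seward removed amenability from Krieger's generator theorem. Combining the main result of \cite{seward_1} with \cite[Theorem~1.5]{seward_weak} gives the following.

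\begin{theorem}[Seward \cite{seward_1,seward_weak}]\label{Thm:Seward}
Suppose a free ergodic probability-preserving action of $G$ has a finite generating partition $\mathcal P$ with $H(\mathcal P^F)<|F|\log k$ for some finite $F\subset G$. Then it has a generating partition with $k$ atoms.
\end{theorem}

Our main result is a topological theorem in the same generality. Write $\La_F(X)$ for the set of patterns of shape $F$ in $X$. For a finite set $K\subset G$ containing the identity $e$, define
\[
h(X)=\inf_F\frac{\log|\La_F(X)|}{|F|},\qquad
h_*(X)=\inf_{X'\cong X}h(X'),\qquad
\lambda(K)=\sup_F\frac{|F|}{|FK|}.
\]
Here $F$ ranges over nonempty finite subsets of $G$, and $X'$ over subshifts conjugate to $X$. If $G$ is amenable, then $\lambda(K)=1$, and $h(X)=h_*(X)$ is the topological entropy \cite{dfr}. The remaining terms are defined in Section~\ref{Sect:Background}.

\begin{theorem}\label{Thm:Main}
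Let $G$ be any countably infinite group. Let $X$ be a nonempty aperiodic $G$-subshift, and let $Y$ be a $G$-SFT that is strongly irreducible with gap $K$ and has no global period. If there is a homomorphism $X\to Y$ and
\[
h_*(X)<\lambda(K)\,h(Y),
\]
then $X$ embeds into $Y$.
\end{theorem}

For amenable groups this is Theorem~\ref{Thm:Bland}, with a proof that does not involve comparison. For every group the right-hand side is at least $|K|^{-2}\log 2$. A full shift has gap $\{e\}$, so in that case nothing is lost, and we obtain a complete description of its aperiodic subsystems.

\begin{corollary}\label{Cor:Full}
Let $G$ be any countably infinite group, let $X$ be a nonempty aperiodic $G$-subshift, and let $k\ge2$. Then $X$ embeds into the full shift on $k$ symbols if and only if $h_*(X)<\log k$. In particular, it embeds as soon as $|\La_F(X)|<k^{|F|}$ for a single finite set $F$.
\end{corollary}

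For example, it suffices that the restrictions of points of $X$ to one amenable subgroup form a subshift of entropy less than $\log k$. Also, every aperiodic subshift with zero naive entropy \cite{burton} embeds into the full shift on two symbols. By \cite{li_rong}, this includes all tame aperiodic subshifts.

Over free groups we can dispense with the homomorphism hypothesis. Since the FEP implies that a subshift is a strongly irreducible SFT \cite[Proposition~3.2]{bland_mcgoff}, the next statement extends Theorem~\ref{Thm:BM} to these groups.

\begin{corollary}\label{Cor:Free}
Let $G$ be a free group of finite positive rank. Let $X$ be a nonempty aperiodic subshift, and let $Y$ be a nonempty SFT that is strongly irreducible with gap $K$. Then there is a homomorphism $X\to Y$, and if $h_*(X)<\lambda(K)h(Y)$, then $X$ embeds into $Y$.
\end{corollary}

Recall that $G$ is \emph{surjunctive} if every embedding of a full $G$-shift into itself is onto. The last corollary shows that a single failure of surjunctivity removes every entropy obstruction beyond a fixed level. For related results on Rokhlin entropy, see \cite{seward_2}.

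\begin{corollary}\label{Cor:Surj}
If $G$ is not surjunctive, then one full shift contains a copy of every aperiodic $G$-subshift.
\end{corollary}

As in \cite{krieger,lightwood_1,bland}, the embedding first records a sparse system of markers and then writes data between them. The new ingredient is the way the data are produced (Proposition~\ref{Prop:Registers}). Each marker holds one large integer, which we call its register. The symbols of $x\in X$ are revealed in a locally determined order, and each symbol is encoded jointly into several registers at once. A register is charged a fraction of the information gained in each nearby translate of $F$. These fractions may be far smaller than one bit, but rounding a large integer costs almost nothing. No block of $x$ is ever coded on its own, so boundaries play no role. The inequality behind this step is the one underlying the inequalities of Shearer and Finner (see \cite{dfr,finner}), and storing data in a single integer is the idea of arithmetic coding in the form of \cite{duda}. Revealing sites one at a time is also the method of \cite{seward_weak}, and sparse labeled markers on general groups appear in \cite{seward_tucker_drob}.

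Two points are left open. For non-amenable groups and targets other than full shifts, we show only that the condition in Theorem~\ref{Thm:Main} is sufficient. Also, $h_*(X)$ bounds the Rokhlin entropy of every invariant measure on $X$, by \cite[Theorem~1.5]{seward_weak}, but we prove no variational principle for it.

Section~\ref{Sect:Background} fixes notation. Section~\ref{Sect:SI} constructs markers in strongly irreducible SFTs, and Section~\ref{Sect:Packing} finds the space in which data will be written. Theorem~\ref{Thm:Main} is proved in Section~\ref{Sect:Proof}, and the corollaries in Section~\ref{Sect:Cor}.

\section{Background and notation}\label{Sect:Background}

\subsection{Countable groups}

Throughout, $G$ is countably infinite, and we call its elements \emph{sites}. We fix an enumeration of $G$, which is used to break ties. Let $K\subset G$ be finite and symmetric with $e\in K$. Two sets $S,S'\subset G$ are \emph{$K$-separated} if $SK\cap S'=\varnothing$, and this relation is symmetric. Note that $|K|^{-1}\le\lambda(K)\le1$ and $\lambda(\{e\})=1$. For an integer $N\geq 0$ we write $[N]=\{1,\dots,N\}$.

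\subsection{Symbolic dynamics}

For a finite alphabet $\A$, the group acts on the full shift $\A^G$ by $\sigma^gx(v)=x(g^{-1}v)$. A \emph{subshift} is a closed invariant subset of a full shift, and a \emph{homomorphism} is a continuous shift-commuting map between subshifts. Homomorphisms are the same as sliding block codes. A subshift is \emph{aperiodic} if the action on it is free. It has \emph{no global period} if the action is faithful.

A \emph{pattern} of shape $S\subset G$ is an element of $\A^S$. We write $x(S)$ for the restriction of $x$ to $S$, and $\La_S(X)=\{x(S):x\in X\}$ for the set of \emph{allowed} patterns of shape $S$. If $p\in\A^S$, then $g\cdot p\in \A^{gS}$ is given by $(g\cdot p)(gs)=p(s)$. We say that $p$ \emph{occurs in $x$ at $g$} if $x(gS)=g\cdot p$.

A subshift $Y\subset\A^G$ is an \emph{SFT} if there is a finite set $W$, called a \emph{window}, such that $y\in Y$ whenever $y(gW)$ is allowed for all $g$. It is \emph{strongly irreducible with gap $K$}, where $K$ is finite and symmetric and contains $e$, if the union of two allowed patterns with $K$-separated shapes is always allowed. By induction and compactness, the same then holds for any family of allowed patterns with pairwise $K$-separated shapes.

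Suppose that to each $x\in X$ we attach data indexed by the sites, such as a subset of $G$ or a family of finite patterns. We call the data a \emph{local function} of $x$ if the data at $g$, translated by $g^{-1}$, range over a finite set and are given by a sliding block code. Our constructions consist of boundedly many steps. In each step a site $g$ inspects a bounded neighborhood, and it makes any choice by a fixed rule after translating $g$ to $e$. Such constructions always yield local functions.

Let $D$ be finite and symmetric with $e\in D$. A \emph{$D$-coloring} is a map $\kappa$ from $G$ to a finite ordered set such that $\kappa(g)\ne\kappa(gd)$ for all $g\in G$ and $d\in D\setminus\{e\}$. Let $\Omega_D$ be the subshift of all $D$-colorings with values in $[\,|D|\,]$. The following lemma is standard; compare \cite[Proposition~4.3]{bland_mcgoff}.

\begin{lemma}\label{Lemma:Colorings}
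\leavevmode
\begin{itemize}
\item[(i)] If $X$ is aperiodic, then some $D$-coloring is a local function of $x\in X$.
\item[(ii)] From a $D$-coloring one can locally compute an element of $\Omega_D$.
\item[(iii)] If $T\neq\varnothing$ and $TT^{-1}\subset D$, then from a $D$-coloring one can locally compute a set $P\subset G$ such that the sets $pT$, $p\in P$, are pairwise disjoint and $PTT^{-1}=G$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness there is a finite set $S$ with $x(S)\neq(\sigma^{d}x)(S)$ for all $x\in X$ and $d\in D\setminus\{e\}$. Coloring $g$ by $(\sigma^{g^{-1}}x)(S)$ gives (i). For (ii) and (iii), treat the color classes in order. In (ii), give $g$ the least new color not yet used in $gD$. In (iii), add $g$ to $P$ if $gT$ misses every $pT$ chosen so far.
\end{proof}

\subsection{Entropy and invariant measures}

By the definition of $h$, every finite set $S$ satisfies
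\begin{equation}\label{Eqn:Lower}
|\La_S(Y)|\ge \exp\bigl(h(Y)|S|\bigr).
\end{equation}
The number $h$ is not a conjugacy invariant when $G$ is non-amenable. For instance, the $K$-block presentation of the full shift on $k$ symbols has $h=(\log k)/\lambda(K)$. This is the reason for introducing $h_*$.

Let $\mu$ be an invariant probability measure on a subshift $\Omega$, and let $R\subset G$ be a local function of $\omega\in\Omega$. The \emph{density} of $R$ is $d(R)=\mu(e\in R)$. By invariance, $\int|S\cap R|\,d\mu=|S|\,d(R)$ for every finite $S$. More generally, if each site sends mass to nearby sites by a local rule, then the expected mass sent by $e$ equals the expected mass received by $e$. We refer to this as the mass transport principle.

\section{Properties of strongly irreducible SFTs}\label{Sect:SI}

In this section $Y$ is an SFT that is strongly irreducible with gap $K$ and has no global period. In particular two distinct symbols $a$ and $b$ occur in $Y$. Every finite set $F$ contains at least $|F|/|K|$ pairwise $K$-separated sites, so $h(Y)\ge|K|^{-1}\log2$.

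We first show that a homomorphism into $Y$ can be overwritten with prescribed patterns.

\begin{lemma}\label{Lemma:Write}
Let $X$ be aperiodic, let $\phi:X\to Y$ be a homomorphism, and let $V\subset G$ be finite and nonempty. Let $(p_g)_{g\in G}$ be a local function of $x\in X$, where $p_g\in\La_{S_g}(Y)$ and the shapes $S_g\subset gV$ are pairwise $K$-separated (and possibly empty). Then there is a homomorphism $\phi':X\to Y$ such that $\phi'(x)(S_g)=p_g$ for all $g$, and $\phi'(x)$ agrees with $\phi(x)$ outside $\bigcup_gS_gK$.
\end{lemma}

\begin{proof}
Let $W$ be a symmetric window for $Y$ containing $e$. For each $S\subset V$, $p\in\La_S(Y)$ and $q\in\La_{SKW^2}(Y)$, use strong irreducibility to fix a point $y_{p,q}\in Y$ that equals $p$ on $S$ and equals $q$ on $SKW^2\setminus SK$. Given $y\in Y$, we \emph{insert} $p$ by replacing $y$ on $SK$ with $y_{p,q}$, where $q=y(SKW^2)$. The result lies in $Y$, because every translate of $W$ either misses $SK$ or lies in $SKW^2$. Translating this operation, we can insert $p_g$ at $g$.

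By Lemma~\ref{Lemma:Colorings}(i), there is a coloring, local in $x$, such that the sets $gVKW^2$ are disjoint for distinct sites $g$ of the same color. Start from $\phi(x)$, go through the colors in order, and insert $p_g$ at every site $g$ of the current color. Simultaneous insertions do not interact. The insertion at $g$ changes only $S_gK$, which misses every other shape $S_{g'}$.
\end{proof}

The next two lemmas supply the parts of a marker. The first says that $Y$ is not minimal. This is known, and the argument is in the style of \cite{bernshteyn}.

\begin{lemma}\label{Lemma:Avoid}
There are a finite set $B\ni e$, a pattern $u\in\La_B(Y)$, and a point $y_*\in Y$ in which $u$ does not occur.
\end{lemma}

\begin{proof}
Choose $B\ni e$ of cardinality $n$ so that the sets $vK$, $v\in B$, are pairwise disjoint. The constant pattern $u=a^B$ is allowed. Let $\xi\in\{0,1\}^G$ be uniformly random, and call $g$ \emph{isolated} if $g$ is the only site of $gK$ at which $\xi$ equals $1$. The event that $gB$ contains no isolated site has probability $(1-2^{-|K|})^n$. It depends only on $\xi(gBK)$, so it is mutually independent of all but $n^2|K|^2$ of the other such events. For large $n$, the Lov\'asz Local Lemma \cite{alon_spencer} and compactness give $\xi$ for which every $gB$ contains an isolated site. Isolated sites are pairwise $K$-separated, so some $y_*\in Y$ has the symbol $b$ at all of them.
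\end{proof}

\begin{lemma}\label{Lemma:Break}
For each $s\neq e$, there are infinitely many $v\in G$ such that $y(v)\ne y(sv)$ for some $y\in Y$.
\end{lemma}

\begin{proof}
At least one such $v$ exists, since $s$ is not a global period. By shift-invariance, whether $v$ has the property depends only on $v^{-1}sv$. By strong irreducibility, it has the property whenever $v^{-1}sv\notin K$. This settles the case in which $s$ has infinitely many conjugates. Otherwise the centralizer of $s$ is infinite, and the set of suitable $v$ is invariant under left multiplication by it.
\end{proof}

We now build $2^n$ markers of size $O(n)$ that can be recognized in any point where $u$ occurs often. For other marker constructions in strongly irreducible subshifts, see \cite{bland,barbieri}.

\begin{prop}\label{Prop:Markers}
Let $B$ and $u$ be as in Lemma~\ref{Lemma:Avoid}, and let $T\subset G$ be finite and nonempty. There is a constant $C$ such that for every $n\ge1$ there are finite sets $\Gamma$ and $\Gamma^+\supset\Gamma K$, with $|\Gamma^+|\le Cn$, and distinct patterns $m_1,\dots,m_{2^n}\in\La_\Gamma(Y)$ with the following property. Suppose that
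\begin{itemize}
\item[(i)] $u$ occurs in $y\in Y$ at every site of a set $P$ with $PTT^{-1}=G$;
\item[(ii)] $M\subset G$, and the sets $c\Gamma^+$, $c\in M$, are pairwise disjoint;
\item[(iii)] $y'\in Y$ agrees with $y$ outside $M\Gamma K$, and at each $c\in M$ one of the $m_j$ occurs in $y'$.
\end{itemize}
Then none of the $m_j$ occurs in $y'$ at a site outside $M$.
\end{prop}

\begin{proof}
Let $Z\ni e$ be a union of $2|K||B|+1$ disjoint left translates of $TT^{-1}$. Under (i), every set $gZ$ contains more than $2|K||B|$ sites of $P$. Put
\[
J=KB^{-1}Z^{-1},\qquad I_0=ZB,\qquad A=I_0J.
\]
Note that $K\subset J$. We choose further sets $I_1,I_2,\dots$, namely one pair $\{v_s,sv_s\}$ as in Lemma~\ref{Lemma:Break} for each $s\in A\setminus\{e\}$, and $n$ singletons. We require the sets $I_iJ$, $i\ge0$, to be pairwise disjoint. This is possible because each choice has to avoid only finitely many elements.

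Let $\Gamma=\bigcup_iI_i$ and $\Gamma^+=\Gamma J$. Then $|\Gamma^+|\le Cn$ with $C$ independent of $n$. Each $m_j$ equals $y_*$ on $I_0$. On each pair it equals an allowed pattern with two different symbols, the same for all $j$. On the singletons it spells the $j$th word in $\{a,b\}^n$. The sets $I_i$ are pairwise $K$-separated, so $m_j$ is allowed.

Assume (i)--(iii), and suppose that $m_j$ occurs in $y'$ at $g$. By the choice of $y_*$, the pattern $u$ occurs in $y'$ at no site of $gZ$. Hence for every $p\in P\cap gZ$, the set $pB$ meets $M\Gamma K$. That is, $p\in cI_iKB^{-1}$ for some $c\in M$ and some $i$, and then $g\in cI_iJ$. The sets $cI_iJ$ are pairwise disjoint, so $(c,i)$ is the same for all these $p$. If $i\ge1$, then $|I_iKB^{-1}|\le2|K||B|<|P\cap gZ|$, which is impossible. Thus $i=0$, and $g=cs$ with $s\in A$.

If $s\ne e$, then the marker at $g$ gives $y'(csv_s)=m_j(v_s)$, while the marker at $c$ gives $y'(csv_s)=m_j(sv_s)$. These symbols differ. Therefore $g=c$.
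\end{proof}

\section{Preliminary packing results}\label{Sect:Packing}

We need a family of separated finite sets on which to write data, and a rule that shares this space among all the sites. The sharing is allowed to be fractional. For this reason the Hahn--Banach theorem suffices, and no form of comparison is needed.

\begin{definition}
Let $\Omega$ be a subshift and $E\subset G$ a finite set. A \emph{transport} with range $E$ is a local function $w(g,v)=w_\omega(g,v)\ge0$ of $\omega\in\Omega$ that vanishes unless $v\in gE$ and satisfies $\sum_vw(g,v)=1$ for all $g$. Its \emph{load} at $v$ is $\sum_gw(g,v)$.
\end{definition}

\begin{lemma}\label{Lemma:Transport}
Let $\Omega$ be a nonempty subshift, and let $s=s_\omega:G\to\{0,1,2,\dots\}$ be a local function of $\omega\in\Omega$. Suppose there is a finite set $E_0$ such that every $gE_0$ contains a site with $s\ge1$. Suppose also that $\int s_\omega(e)\,d\mu\ge\theta_1$ for every invariant probability measure $\mu$ on $\Omega$. If $0<\theta<\theta_1$, then there is a transport whose load at each $v$ is at most $s(v)/\theta$.
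\end{lemma}

\begin{proof}
Let $L_w(\omega)$ be the load of $w$ at $e$, and let $\bar s(\omega)=s_\omega(e)$. Fix $\delta>0$. We claim that some transport satisfies $\theta_1L_w<\bar s+\delta$ everywhere.

Suppose not. The functions $\theta_1L_w-\bar s$ then form a convex subset of $C(\Omega)$ that is disjoint from the open convex set $\{f:f<\delta\}$. By the Hahn--Banach theorem, there is a probability measure $\nu$ such that
\[
\theta_1\int L_w\,d\nu\ge\delta+\int\bar s\,d\nu\qquad\text{for every transport }w.
\]
Put $\nu_g=\sigma^g_*\nu$. A finite clopen partition $(A_g)_{g\in E}$ of $\Omega$ defines a transport, in which $e$ sends all its mass to $g$ when $\omega\in A_g$. For this transport, $\int L_w\,d\nu=\sum_{g\in E}\nu_g(A_g)$. Clopen partitions approximate Borel ones, so the infimum of these sums is the total mass of the measure $\bigwedge_{g\in E}\nu_g$. As $E$ increases to $G$, that mass decreases to the mass of $\nu_\infty=\bigwedge_{g\in G}\nu_g$. The measure $\nu_\infty$, which may be zero, is invariant and is dominated by $\nu$. Hence
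\[
\theta_1\nu_\infty(\Omega)\ge\delta+\int\bar s\,d\nu\ge\delta+\int\bar s\,d\nu_\infty\ge\delta+\theta_1\nu_\infty(\Omega).
\]
This contradiction proves the claim.

Take $w$ as in the claim. Let each site $g$ with $s(g)=0$ pass on everything it receives, which is less than $\delta/\theta_1$, to a site of $gE_0$ with $s\ge1$. The new load vanishes where $s=0$. Elsewhere it is at most $(s+\delta+\delta|E_0|)/\theta_1$, which is at most $s/\theta$ if $\delta$ is small enough.
\end{proof}

The next construction is a greedy packing of the kind introduced by Ornstein and Weiss \cite{ornstein_weiss}. It leaves room for a sparse set $P$, where we will later write the pattern $u$.

\begin{prop}\label{Prop:Packing}
Let $K\ni e$ be finite and symmetric, let $B\ni e$ be finite, and let $0<\theta<\lambda(K)$. There are nonempty finite sets $D,T,V,E$ and local functions of $\omega\in\Omega_D$, namely a set $P$, a family of sets $(S_v)_{v\in G}$, and a transport $w$ with range $E$, such that
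\begin{itemize}
\item[(i)] $BK\subset T$, the sets $pT$, $p\in P$, are pairwise disjoint, and $PTT^{-1}=G$;
\item[(ii)] $S_v\subset vV\setminus PBK$, and the sets $S_v$ are pairwise $K$-separated;
\item[(iii)] the load of $w$ at each $v$ is at most $|S_v|/\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $V$ and $\theta_2$ with $\theta<\theta_2<|V|/|VK|$, and put $\rho=\theta_2|VK|/|V|<1$. Choose $\varepsilon>0$ with $\theta_1:=\theta_2(1-2\varepsilon)>\theta$, and $m\geq 1$ with $\rho^m\le\varepsilon$. Choose $t\in G$ with $tVK\cap BK=\varnothing$, and a finite set $T\supset BK\cup tVK$ with $|T|\ge|BK|/\varepsilon$. Let $D=TT^{-1}\cup VK(VK)^{-1}$. Lemma~\ref{Lemma:Colorings}(iii) gives a set $P$ satisfying (i).

Begin with $R=G\setminus PBK$ and with every $S_v$ empty. Make $m$ passes through the colors of $\omega$. When its color comes up, a site $v$ tests whether
\[
|vV\cap R|\ge\theta_2|vVK\cap R|.
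\]
If so, it adds $vV\cap R$ to $S_v$ and removes $vVK$ from $R$. Sites of the same color have disjoint sets $vVK$, so they do not interfere. Whenever $g$ is added to some $S_v$, all of $gK$ leaves $R$. This proves (ii).

For (iii) we apply Lemma~\ref{Lemma:Transport} with $s(v)=|S_v|$. If $p\in P$ and $v=pt$, then $vVK\subset pT\setminus pBK$, so initially $vVK\subset R$. Therefore either $v$ passes its first test and acquires a nonempty set, or a site $v'\in vVK(VK)^{-1}$ has already removed a point of $vVK$ from $R$. In the second case $S_{v'}\neq\varnothing$. So the first hypothesis of the lemma holds with $E_0=TT^{-1}tVK(VK)^{-1}$.

Now let $\mu$ be an invariant probability measure on $\Omega_D$, and let $R_i$ be the set $R$ after $i$ passes. Since $d(P)\le1/|T|$, we have $d(R_0)\ge1-\varepsilon$. Every $v$ satisfies
\[
|vV\cap R_{i+1}|\le\theta_2|vVK\cap R_i|.
\]
Indeed, the left side is zero if $v$ passes its test in this pass. If it fails, the inequality follows because $R$ only shrinks. Integrating gives $d(R_{i+1})\le\rho\,d(R_i)$, so $d(R_m)\le\varepsilon$. Finally, $|S_v|$ is at least $\theta_2$ times the number of sites that $v$ removes from $R$. By the mass transport principle,
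\[
\int|S_e|\,d\mu\ge\theta_2\bigl(d(R_0)-d(R_m)\bigr)\ge\theta_1.
\]
Lemma~\ref{Lemma:Transport} now gives $w$.
\end{proof}

\section{Proof of Theorem \ref{Thm:Main}}\label{Sect:Proof}

We recall the statement.

\begin{main-result}
Let $G$ be any countably infinite group. Let $X$ be a nonempty aperiodic $G$-subshift, and let $Y$ be a $G$-SFT that is strongly irreducible with gap $K$ and has no global period. If there is a homomorphism $X\to Y$ and $h_*(X)<\lambda(K)h(Y)$, then $X$ embeds into $Y$.
\end{main-result}

After replacing $X$ by a conjugate subshift, we may choose a nonempty finite set $F_0$ and $0<\theta<\lambda(K)$ such that
\[
\alpha:=\frac{\log|\La_{F_0}(X)|}{|F_0|}<\theta\,h(Y).
\]
Take $B$ and $u$ from Lemma~\ref{Lemma:Avoid}, then $D,T,V,E$ from Proposition~\ref{Prop:Packing}, and then $C$ from Proposition~\ref{Prop:Markers}. These remain fixed.

Given $n\geq 1$, take $\Gamma$, $\Gamma^+$ and $m_1,\dots,m_{2^n}$ from Proposition~\ref{Prop:Markers}, and let $F'\subset G$ be any set of cardinality $n^2$. Let $F$ be the smallest symmetric set containing
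\[
\{e\}\cup D\cup F_0\cup E\cup\Gamma^+\cup\Gamma KV^{-1}\cup F'E,
\]
and put $\tau=2^n|F|^2$. Since $|F|=O(n^2)$, we can fix $n$ so large that
\begin{equation}\label{Eqn:n}
|F|^{12}\le2^n\qquad\text{and}\qquad\bigl(\theta h(Y)-\alpha\bigr)n^2\ge Cn\,h(Y)+\log(\tau+1).
\end{equation}

The proof has three parts. We first derive from $x\in X$ a sparse labeled set, called its frame. We then compress $x$ into one integer for each point of the frame. Finally we write the frame and these integers into a point of $Y$.

\subsection{The frame}

By Lemma~\ref{Lemma:Colorings} and \eqref{Eqn:n}, we can locally compute from $x$ an $F^{12}$-coloring $j:G\to[2^n]$, and a set $M$ such that the sets $cF$, $c\in M$, are pairwise disjoint and $MF^2=G$. The \emph{frame} of $x$ is the set $M$ together with the labels $j(c)$, $c\in M$. Everything else in this subsection is a local function of the frame.

Partition $G$ into \emph{cells} $Q_c$, $c\in M$, as follows. A site of $cF$ belongs to $Q_c$. Any other site $g$ belongs to $Q_c$ for the $c\in M\cap gF^2$ with $g^{-1}c$ earliest in the enumeration of $G$. Thus $cF\subset Q_c\subset cF^2$. For $g\in Q_c$, set
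\[
\kappa(g)=\bigl(j(c),\,c^{-1}g\bigr).
\]
This is an $F^8$-coloring. To see this, let $g\in Q_c$ and $g'\in Q_{c'}$ be distinct with $g^{-1}g'\in F^8$. If $c=c'$, then the second coordinates differ. If $c\neq c'$, then $c^{-1}c'\in F^{12}$ and the first coordinates differ. There are at most $\tau$ colors, and we regard them as elements of $[\tau]$.

Since $D\subset F^8$, Lemma~\ref{Lemma:Colorings}(ii) turns $\kappa$ into an element of $\Omega_D$. Proposition~\ref{Prop:Packing} then gives $P$, $(S_v)$ and $w$. For $f\in G$ and $c\in M$, define
\[
s_c=\sum_{v\in Q_c}|S_v|,\qquad\beta(f,c)=\sum_{v\in Q_c}w(f,v).
\]
Then
\begin{equation}\label{Eqn:Beta}
\sum_{c\in M}\beta(f,c)=1\qquad\text{and}\qquad n^2\le\sum_{f\in G}\beta(f,c)\le\frac{s_c}{\theta}.
\end{equation}
The upper bound is Proposition~\ref{Prop:Packing}(iii). The lower bound holds because every $f\in cF'$ has $fE\subset Q_c$, and so $\beta(f,c)=1$.

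\subsection{The registers}

The following proposition is the heart of the proof.

\begin{prop}\label{Prop:Registers}
There is a family of integers $(r(c))_{c\in M}$, which is a local function of $x$, such that
\[
1\le r(c)\le(\tau+1)\exp(\alpha s_c/\theta)\qquad\text{for all }c\in M,
\]
and such that $x$ is determined by its frame together with $r$.
\end{prop}

\begin{proof}
Imagine that the symbols of $x$ at the sites of color $t$ are revealed at time $t$. For $f\in G$ and $0\le t\le\tau$, let $\ell_t(f)\ge1$ be the number of patterns in $\La_{fF_0}(X)$ that agree with $x$ at every site of $fF_0$ of color at most $t$. For $c\in M$, define
\[
R_t(c)=\prod_{f\in G}\ell_t(f)^{\beta(f,c)/|F_0|},\qquad N_t(c)=\bigl\lfloor(\tau+1-t)R_t(c)\bigr\rfloor.
\]
The product is finite. At time $t$, the register at $c$ will hold an element of $[N_t(c)]$. We have $\ell_\tau(f)=1$ and $\ell_0(f)=\exp(\alpha|F_0|)$, so \eqref{Eqn:Beta} gives
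\begin{equation}\label{Eqn:Ends}
N_\tau(c)=1,\qquad N_0(c)\le(\tau+1)\exp(\alpha s_c/\theta).
\end{equation}
The factor $\tau+1-t$ pays for rounding: since $R_{t-1}(c)\ge1$,
\begin{equation}\label{Eqn:Round}
N_{t-1}(c)\ge(\tau+1-t)R_{t-1}(c)\qquad\text{for }1\le t\le\tau.
\end{equation}

\emph{The registers used by a site.} For $g\in G$, let
\[
M_g=\{c\in M:\beta(f,c)>0\text{ for some }f\in gF_0^{-1}\}.
\]
If $c\in M_g$, then $Q_c$ meets $gF_0^{-1}E$, so $c\in gF^4$. As $\kappa$ is an $F^8$-coloring, the sets $M_g$ are pairwise disjoint for sites $g$ of any one color $t$. This has two consequences.
\begin{itemize}
\item[(a)] If $\kappa(g)=t$, $c\in M_g$ and $\beta(f,c)>0$, then $fF_0$ contains no site of color $t$, except possibly $g$.
\item[(b)] If $c$ lies in no $M_g$ with $\kappa(g)=t$, then $R_t(c)=R_{t-1}(c)$, and so $N_t(c)\le N_{t-1}(c)$.
\end{itemize}

\emph{Coding one symbol.} Fix $g$ with $\kappa(g)=t$, and let $a$ range over the alphabet of $X$. For $f\in gF_0^{-1}$, let $\ell^a(f)$ be the number of patterns counted by $\ell_{t-1}(f)$ that have the symbol $a$ at $g$. Thus
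\begin{equation}\label{Eqn:Split}
\sum_a\ell^a(f)=\ell_{t-1}(f)\qquad\text{for }f\in gF_0^{-1}.
\end{equation}
For all other $f$, let $\ell^a(f)=\ell_{t-1}(f)$. For $c\in M_g$, define
\[
R^a(c)=\prod_{f\,:\,\beta(f,c)>0}\ell^a(f)^{\beta(f,c)/|F_0|},\qquad N^a(c)=\bigl\lfloor(\tau+1-t)R^a(c)\bigr\rfloor.
\]
These numbers depend only on the frame and on the symbols of $x$ revealed before time $t$. By (a), we have $N^{x(g)}(c)=N_t(c)$.

Each of the $|F_0|$ sites $f\in gF_0^{-1}$ satisfies $\sum_{c\in M_g}\beta(f,c)=1$. The inequality of arithmetic and geometric means therefore gives
\[
\prod_{c\in M_g}\frac{R^a(c)}{R_{t-1}(c)}
=\prod_{f\in gF_0^{-1}}\left(\frac{\ell^a(f)}{\ell_{t-1}(f)}\right)^{1/|F_0|}
\le\frac1{|F_0|}\sum_{f\in gF_0^{-1}}\frac{\ell^a(f)}{\ell_{t-1}(f)}.
\]
By \eqref{Eqn:Split}, the right side sums to $1$ over $a$. Together with \eqref{Eqn:Round}, this yields
\[
\sum_a\prod_{c\in M_g}N^a(c)\le\prod_{c\in M_g}(\tau+1-t)R_{t-1}(c)\le\prod_{c\in M_g}N_{t-1}(c).
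\]
Hence there is an injection
\[
\iota_g:\ \bigsqcup_a\ \{a\}\times\prod_{c\in M_g}[N^a(c)]\ \longrightarrow\ \prod_{c\in M_g}[N_{t-1}(c)].
\]
To make it canonical, order $M_g$ by the position of $g^{-1}c$ in the enumeration of $G$. Order both sides lexicographically, and send the $i$th element on the left to the $i$th element on the right. Then $\iota_g$ is determined by the frame and by the symbols revealed before time $t$, within a bounded neighborhood of $g$.

\emph{Encoding.} We define $r_t(c)\in[N_t(c)]$ by downward induction on $t$, starting from $r_\tau(c)=1$. Given $r_t$, set
\[
\bigl(r_{t-1}(c)\bigr)_{c\in M_g}=\iota_g\Bigl(x(g),\,\bigl(r_t(c)\bigr)_{c\in M_g}\Bigr)
\]
for each site $g$ of color $t$. For all remaining $c$, set $r_{t-1}(c)=r_t(c)$, which is permitted by (b). Let $r=r_0$. There are $\tau$ steps and each is local, so $r$ is a local function of $x$. The required bound is \eqref{Eqn:Ends}.

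\emph{Decoding.} Suppose we know the frame, $r_{t-1}$, and the symbols of $x$ at all sites of color less than $t$. Then we know $\iota_g$ for each $g$ of color $t$. Inverting these injections gives $r_t$ and the symbols of $x$ at the sites of color $t$. By induction on $t$, the frame and $r_0$ determine $x$.
\end{proof}

\subsection{The embedding $\psi:X\to Y$}

We first clear space for the markers by setting $S'_v=S_v\setminus M\Gamma K$. If $S_v$ meets $c\Gamma K$, then $v\in c\Gamma KV^{-1}\subset Q_c$. So the disjoint sets $S_v$ with $v\in Q_c$ lose at most $|\Gamma K|\le Cn$ sites in total. By \eqref{Eqn:Beta} we have $s_c\ge\theta n^2$. Hence \eqref{Eqn:Lower} and \eqref{Eqn:n} give
\[
\prod_{v\in Q_c}|\La_{S'_v}(Y)|\ge\exp\bigl(h(Y)(s_c-Cn)\bigr)\ge(\tau+1)\exp(\alpha s_c/\theta)\ge r(c).
\]
Order the set $\prod_{v\in Q_c}\La_{S'_v}(Y)$ lexicographically after translating it by $c^{-1}$, and let $(p_v)_{v\in Q_c}$ be its $r(c)$th element. The family $(p_v)_{v\in G}$ is a local function of $x$.

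Starting from the given homomorphism $X\to Y$, apply Lemma~\ref{Lemma:Write} three times, to write in turn
\begin{itemize}
\item[(1)] the patterns $p_v$, for $v\in G$;
\item[(2)] the patterns $p\cdot u$, for $p\in P$;
\item[(3)] the patterns $c\cdot m_{j(c)}$, for $c\in M$.
\end{itemize}
The shapes are pairwise $K$-separated in each case. This follows from Proposition~\ref{Prop:Packing}(ii) in (1), from $BK\subset T$ in (2), and from $\Gamma K\subset F$ in (3). Let $\psi:X\to Y$ be the resulting homomorphism. The following lemma completes the proof of Theorem~\ref{Thm:Main}.

\begin{lemma}
The homomorphism $\psi$ is injective.
\end{lemma}

\begin{proof}
Let $y$ be the point obtained from $x$ after step (2), and let $y'=\psi(x)$. Since $\Gamma^+\subset F$, the hypotheses of Proposition~\ref{Prop:Markers} hold. So $M$ is exactly the set of sites at which one of the $m_j$ occurs in $y'$, and the marker at $c$ shows $j(c)$. Thus $y'$ determines the frame, and with it the cells $Q_c$ and the sets $S'_v$.

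Steps (2) and (3) change symbols only in $PBK$ and $M\Gamma K$, which miss every $S'_v$. Hence $p_v=y'(S'_v)$ for all $v$, and these patterns determine $r$. By Proposition~\ref{Prop:Registers}, the frame and $r$ determine $x$.
\end{proof}

\section{Proofs of the corollaries}\label{Sect:Cor}

\begin{proof}[Proof of Corollary~\ref{Cor:Full}]
The full shift $Y$ on $k$ symbols is an SFT with gap $\{e\}$ and no global period, and $h(Y)=\log k$. A constant map is a homomorphism $X\to Y$. So Theorem~\ref{Thm:Main} gives an embedding if $h_*(X)<\log k$.

Conversely, suppose $X$ embeds into $Y$. The image $X'$ is aperiodic, so $X'\ne Y$. Being closed, it omits some pattern of a finite shape $F$. Hence $|\La_F(X')|<k^{|F|}$, and $h_*(X)<\log k$.
\end{proof}

The homomorphism in Corollary~\ref{Cor:Free} is built by satisfying the constraints of $Y$ one edge at a time. The idea is close to local mending in distributed computing \cite{balliu}.

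\begin{proof}[Proof of Corollary~\ref{Cor:Free}]
Let $\Sigma$ be a free basis of $G$, and let $U_r$ be the ball of radius $r$ about $e$ in the Cayley tree. For the first assertion we may replace $Y$ by a higher block presentation, which is again strongly irreducible. We may therefore assume that every symbol occurs in $Y$, and that a labeling of $G$ lies in $Y$ if and only if every edge is \emph{good}, meaning that it carries an allowed pattern. A labeling of a subtree whose edges are all good is allowed, since it can be extended outward one edge at a time. Choose $r\geq1$ so that $U_r$ is a gap for this presentation.

Take a $U_{2r+2}$-coloring that is a local function of $x\in X$. Start with a constant labeling and with no edge \emph{active}. We activate the edges $\{g,gs\}$, $s\in\Sigma$, in finitely many rounds, indexed by $s$ and the color of $g$. Throughout, every active edge will be good.

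To activate $\{g,gs\}$, let $\mathcal T$ be the set of sites of $gU_{r+1}$ joined to $g$ by paths of active edges. It is a subtree with good edges, so its labeling is allowed. Because the Cayley graph is a tree, $gs\notin\mathcal T$. Choose a symbol $a$ for $g$ that would make $\{g,gs\}$ good. By strong irreducibility, some allowed pattern on $\mathcal T$ has $a$ at $g$ and agrees with the current labels on $\mathcal T\setminus gU_r$. Substitute this pattern and declare the edge active. Any previously active edge with an endpoint in $\mathcal T\cap gU_r$ lies in $\mathcal T$, so it remains good.

This step involves only $gU_{r+1}$, so the steps of a single round do not interact. After the last round all edges are good. The final labeling thus lies in $Y$ and is a local function of $x$, which proves the first assertion.

Return to the original presentation, and suppose that $h_*(X)<\lambda(K)h(Y)$. Then $h(Y)>0$, so two symbols occur in $Y$. Every $s\ne e$ has a power $s^i\notin K$, and strong irreducibility gives $y\in Y$ with $y(e)\ne y(s^i)$. So $Y$ has no global period, and Theorem~\ref{Thm:Main} applies.
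\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Surj}]
Let $\pi:\A^G\to\A^G$ be an embedding that is not onto, and put $q=|\A|\geq2$. There are a finite set $F$ and $0<\eta\le1$ with $|\La_F(\pi(\A^G))|=q^{(1-\eta)|F|}$. Every subshift can be viewed as a subshift of $(\A^m)^G$ for some $m$.

Suppose $X\subset(\A^m)^G$ is nonempty and aperiodic, and $m>1/\eta$. Applying $\pi$ to each of the $m$ coordinates gives a conjugate subshift with at most $q^{m(1-\eta)|F|}<q^{(m-1)|F|}$ patterns of shape $F$. By Corollary~\ref{Cor:Full}, $X$ embeds into $(\A^{m-1})^G$. Repeating this, we find that every aperiodic subshift embeds into the full shift on $q^{\lfloor1/\eta\rfloor}$ symbols.
\end{proof}

\end{document}
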